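\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{conjecture}[definition]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nb}{Nb}
\DeclareMathOperator{\bd}{bd}

\title{A proof of universal finite generation in the homology of graph braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the universal finite generation conjecture of Knudsen--Ramos: for each number of particles, finitely many graphs generate the homology of the configuration spaces of all graphs under topological embeddings. In the unordered case, we show further that homology in degree $i$ is generated under edge stabilization by classes with at most $2i$ particles, so that one finite list serves for all numbers of particles at once. It follows that the torsion in the $i$th homology of graph braid groups has exponent bounded in terms of $i$ alone.
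\end{abstract}

\maketitle

\section{Introduction}

Homology classes in configuration spaces of graphs tend to come from small subgraphs: a particle circles a cycle, two particles trade places at a trivalent vertex, and so on. Write $F_n(G)$ and $B_n(G)$ for the ordered and unordered configuration spaces of $n$ points in the graph $G$.

\begin{definition}
A set $\cG$ of graphs \emph{generates} $H_i(F_n(G))$ if this group is spanned by the images of the groups $H_i(F_n(H))$, where $H$ runs over the subspaces of $G$ homeomorphic to members of $\cG$. We use the same language for $B_n(G)$ and for other coefficients.
\end{definition}

\begin{conjecture}[{Knudsen--Ramos \cite[Conj. 1.2]{KR}}]\label{conj:ufg}
Given $i$ and $n$, some finite set of graphs generates $H_i(F_n(G))$ for every graph $G$.
\end{conjecture}

The main theorem of \cite{KR} derives this statement from two Noetherianity conjectures, the categorical graph minor conjecture of \cite{MPR} and a categorical form of Robertson's conjecture. Ai and Shi have since disproved the first of these \cite{AS}. We prove Conjecture \ref{conj:ufg} unconditionally by a different route.

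\begin{theorem}\label{thm:main}
For each $n$, there is a finite set $\cG_n$ of graphs that generates $H_i(F_n(G);\Lambda)$ and $H_i(B_n(G);\Lambda)$ for every graph $G$, every degree $i$, and every Abelian group $\Lambda$.
\end{theorem}

In the unordered case, the dependence on $n$ can be removed. Set $B(G)=\bigsqcup_n B_n(G)$ and refer to $n$ as the \emph{weight}. Adding particles to edges makes $H_i(B(G))$ a module over the polynomial ring $\Z[E]$ on the edges of $G$ \cite{ADK2}.

\begin{theorem}\label{thm:uniform}
If $G$ has no isolated vertices, then the $\Z[E]$-module $H_i(B(G))$ is generated in weights at most $2i$. It is therefore generated by classes arising from subspaces homeomorphic to members of the finite set $\cG_0\cup\dots\cup\cG_{2i}$, which depends only on $i$.
\end{theorem}

The bound $2i$ is attained by a disjoint union of $i$ tripods.

\begin{corollary}\label{cor:torsion}
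For each $i$, a single positive integer annihilates the torsion in $H_i(B_n(G))$ for all $n$ and $G$. For each $n$, a single positive integer annihilates the torsion in $H_*(F_n(G))$ for all $G$.
\end{corollary}

The first integer must depend on $i$, since An has shown that torsion of every order occurs \cite{An}.

Universal generators were previously known for $i=1$ \cite{KP,CL}, for $n=2$ \cite{HNT}, for $i=2$ and planar graphs in the unordered case \cite{AK}, and for trees with loops \cite{CL}, wheels \cite{MS}, and cographs \cite{KR}. In the unordered case, finite generation under contractions and bounded torsion are known when the first Betti number is fixed \cite{PR}. Ai and Shi prove a Noetherianity theorem for modules that see a minor morphism only through its effect on edge sets \cite{AS}. It does not apply here, since already $H_1(F_1(G))$ depends on which edges are contracted.

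In outline, we show that the homology coming from any sufficiently large graph is generated by its proper minors. There are three mechanisms. Two of them exploit local repetition, which we call a \emph{train} when it runs along a line and a \emph{nest} when it surrounds a point. The third applies in the presence of a large clique minor. A limiting argument shows that a large graph with no large clique minor contains a long train or a nest. Theorem \ref{thm:uniform} then follows from a short argument in commutative algebra.

The division into cases is modeled on the irrelevant vertex method of Robertson--Seymour \cite{RS}, although we use neither their structure theory nor the graph minor theorem. Lemma \ref{lem:design} is a design for the induction principle in the sense of Buss--Pitassi \cite{BP}. The limiting argument uses ideas of Benjamini--Schramm \cite{BS}, Aldous--Lyons \cite{AL}, and Burton--Keane \cite{BK}. The weight bound adapts the approximation technique of Conca--Herzog \cite{CH} and Derksen--Sidman \cite{DS}.

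\begin{remark}
Because it relies on compactness, the proof gives no explicit description of $\cG_n$. We prove nothing uniform in $n$ for ordered configurations, and we do not decide the categorical Robertson conjecture.
\end{remark}

\subsection{Conventions} A graph is a finite CW complex of dimension at most $1$, except for the limit objects of Sections \ref{sec:clique} and \ref{sec:excluded}. In Sections \ref{sec:discrete}--\ref{sec:excluded}, graphs are simple. For a set $U$ of vertices, $\Nb(U)$ is the set of vertices outside $U$ with a neighbor in $U$, and $\overline U$ is the subgraph formed by $U$, $\Nb(U)$, and the edges having an end in $U$. Ultraproducts are taken along a nonprincipal ultrafilter on $\mathbb N$. A subset of an ultraproduct is \emph{internal} if it is an ultraproduct of subsets, and ``finite'' always has its ordinary meaning. Homology is integral unless otherwise specified.

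\section{Discrete configurations}\label{sec:discrete}

We begin by recasting Theorem \ref{thm:main} as a statement about cellular chains. Until Section \ref{sec:stabilization}, we fix $n\geq1$ and set
\[
d=2n+2,\qquad N=2^d.
\]
Chains on configuration spaces have coefficients in an arbitrary Abelian group $\Lambda$, on which none of our constants will depend.

Write $C(G)$ for the cellular chain complex of $G$. Write $\Sym(G)$ for the free graded commutative algebra on $C(G)\otimes\Z^n$, which is polynomial on vertices and exterior on edges. A monomial is a product of cells, each carrying one of $n$ colors, and we call these factors \emph{particles}. The \emph{support} of a chain is the smallest subgraph containing its particles. When we say that a chain has at most (or at least) $a$ particles of some kind, we mean that each of its monomials does.

\begin{definition}
A monomial is \emph{admissible} if its particles have pairwise disjoint closures. We write $D_m(G)\subseteq\Sym(G)\otimes\Lambda$ for the subcomplex spanned by the admissible monomials with $m$ particles.
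\end{definition}

The complex $D_n(G)$ splits according to the number of particles of each color. The summand in which every color occurs once is the cellular chain complex of a subspace of $F_n(G)$, namely the union of the products of $n$ disjoint closed cells. The summand in which only the first color occurs is the cellular chain complex of the image of this subspace in $B_n(G)$.

\begin{theorem}[Abrams \cite{A}]\label{thm:abrams}
If $G$ is obtained from some graph by subdividing each edge into at least $n+2$ edges, then these subspaces are deformation retracts of $F_n(G)$ and $B_n(G)$.
\end{theorem}

A degree-preserving linear map $f:C(G)\to C(G')$ extends multiplicatively to a color-preserving map $f_*:\Sym(G)\to\Sym(G')$, which is a chain map if $f$ is. We call $f$ \emph{separated} if it sends cells with disjoint closures to chains with disjoint supports. In this case, $f_*$ carries $D_m(G)$ into $D_m(G')$.

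\begin{definition}
Suppose given disjoint trees $T_v\subseteq G$ with base vertices $\varphi(v)$, one for each vertex of $H$, and an edge $\hat e$ joining $T_u$ to $T_v$ for each edge $e=uv$ of $H$. The associated \emph{minor map} $\varphi:H\to G$ is the chain map $C(H)\to C(G)$ sending $v$ to $\varphi(v)$ and $e$ to the path from $\varphi(u)$ to $\varphi(v)$ in $T_u\cup\hat e\cup T_v$. Its \emph{image} is the union of these vertices and paths.
\end{definition}

Minor maps are separated, are closed under composition, and include the inclusions of subgraphs. In particular, $\varphi(v)$ lies in the support of $\varphi(c)$ only if $v$ lies in the closure of the cell $c$.

\begin{definition}
The graph $G$ is \emph{reducible} if, for every $\Lambda$, each cycle in $D_n(G)$ is a sum of cycles $\varphi_*(y)$, where $\varphi:H\to G$ is a minor map, $H$ has fewer cells than $G$, and $y$ is a cycle in $D_n(H)$.
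\end{definition}

The next four sections are devoted to the following result.

\begin{theorem}\label{thm:irreducible}
Up to isomorphism, only finitely many graphs are irreducible.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Subdivide $G$ as in Theorem \ref{thm:abrams}. By induction on the number of cells, every cycle in $D_n(G)$ is a sum of cycles supported in images of minor maps $H\to G$ with $H$ irreducible. The same is then true within each of the two summands above. The part of such an image lying in $T_v$ is a tree with at most $\deg(v)+1$ leaves, so each $H$ gives rise to only finitely many homeomorphism types of images. Let $\cG_n$ consist of these types, and let $\cG_0$ consist of the empty graph.
\end{proof}

\section{Designs and trains}\label{sec:trains}

There is no injection from a finite set to a smaller one. A signed combination of maps can nevertheless look injective to an observer who sees only $d$ points at a time, and a configuration of $n$ particles is such an observer.

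Given a formal integer combination $\mu=\sum_\tau\mu(\tau)\,\tau$ of maps $X\to Y$ and a subset $I\subseteq X$, the \emph{marginal} $\mu_I$ is obtained by restricting each map to $I$ and collecting terms. We call $\mu$ a \emph{$d$-design} if its coefficients sum to $1$ and $\mu_I$ involves only injective maps whenever $|I|\leq d$.

\begin{lemma}\label{lem:design}
If $L+1\geq2^d$, there is a $d$-design of maps $\tau:\{0,\dots,L\}\to\{1,\dots,L\}$ with $\tau(j)\in\{j,j+1\}$ for all $j$. Consequently, every finite set admits a $d$-design of maps to $\{1,\dots,2^d\}$.
\end{lemma}
\begin{proof}
Encode $\tau$ by the binary word $w$ with $\tau(j)=j+1-w_j$. The words in question are those that begin with $0$ and end with $1$. The map $\tau$ is nondecreasing, and it fails to be injective on $I$ exactly when $w_jw_{j+1}=01$ for some $j,j+1\in I$.

Define a combination $\mu^r$ of words of length $2^r$ by $\mu^1=01$ and
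\[
\mu^{r+1}=\mu^r\cdot\mathbf 1+\mathbf 0\cdot\mu^r-\mu^r\cdot\mu^r,
\]
where the product is concatenation and $\mathbf 0$ and $\mathbf 1$ are the constant words of length $2^r$. We check by induction that $\mu^r$ is an $r$-design. Let $|I|\leq r+1$. If $I$ lies in one half of the word, then two of the three marginals cancel, leaving a constant word. Otherwise, $I$ has at most $r$ points in each half, so the inductive hypothesis applies to both halves, and none of the three terms has $01$ at the junction. Now pad $\mu^d$ on the right with ones.

A composite of $d$-designs is a $d$-design, so the last claim follows by iteration.
\end{proof}

\begin{definition}\label{def:train}
A \emph{train} of length $L$ in $G$ consists of a set $A$ of vertices, disjoint $k$-tuples $S_0,\dots,S_L$ of distinct vertices outside $A$ (for some $k\geq0$), and subgraphs $O,R_1,\dots,R_L$ containing $A$, subject to the following conditions.
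\begin{enumerate}
\item The graph $G$ is the edge-disjoint union of these subgraphs. The \emph{block} $R_j$ contains $S_{j-1}$ and $S_j$, the subgraph $O$ contains $S_0$ and $S_L$, and there are no further overlaps.
\item The block $R_j$ contains $k$ disjoint paths that avoid $A$ and join $S_{j-1}$ to $S_j$ in order. It also contains a vertex outside $A\cup S_{j-1}\cup S_j$.
\item For $j<L$, there is a minor map $\varphi_j:R_j\to R_{j+1}$ that fixes $A$ pointwise and carries $S_{j-1}$ and $S_j$ to $S_j$ and $S_{j+1}$ in order.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:train}
A graph containing a train of length $(n+1)N$ is reducible.
\end{proposition}
\begin{proof}
First consider a train of length $N$. Let $G'$ be obtained from $G$ by replacing $R_1$ with $k$ edges joining $S_0$ to $S_1$. Then $G'$ has fewer cells than $G$, and the paths in $R_1$ give a minor map $\iota:G'\to G$. We construct a chain map $\theta':D_n(G)\to D_n(G')$.

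Let $\mu$ be the design of Lemma \ref{lem:design} for $L=N$. Let $I\subseteq\{0,\dots,N\}$ contain $0$ and $N$ and have at most $d$ elements, and let $G_I$ be the union of $O$ and the blocks $R_j$ with $j-1,j\in I$. A map $\tau$ occurring in $\mu_I$ is strictly increasing, with $\tau(0)=1$ and $\tau(N)=N$. In particular, no other element of $I$ is sent to $1$. We reset $\tau(0)$ to $0$.

Define a chain map $f_\tau:C(G_I)\to C(G')$ to be the identity on $O$ and as follows on $R_j$. Map $R_j$ to $R_{\tau(j)}$ by the identity or by $\varphi_j$. If $\tau(j)-\tau(j-1)=2$, prolong this map backward along the $k$ paths of the preceding block, using the $k$ new edges if $j=1$. The result is a minor map from $R_j$ to the part of the train between $S_{\tau(j-1)}$ and $S_{\tau(j)}$, which carries $S_{j-1}$ and $S_j$ to these tuples and fixes $A$. Since $\tau$ is strictly increasing, these parts meet one another and $O$ only in $A$ and in the images of shared tuples. Hence $f_\tau$ is separated.

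An admissible monomial $\beta$ with $n$ particles is supported in some $G_I$, since $d=2n+2$. Set
\[
\theta'(\beta)=\sum_\tau\mu_I(\tau)\,(f_\tau)_*\beta.
\]
The value of $f_\tau$ on a vertex of $S_j$ depends only on $\tau(j)$, and its value on any other cell of $R_j$ depends only on $\tau(j-1)$ and $\tau(j)$. Thus $\theta'(\beta)$ is independent of $I$. As $\partial\beta$ is also supported in $G_I$, the map $\theta'$ is a chain map. The endomorphism $\theta=\iota_*\theta'$ leaves the particles in $O$ alone and replaces each of the others by particles outside $O$. Because the coefficients of $\mu$ sum to $1$, it fixes every monomial supported in $O$.

Now cut a train of length $(n+1)N$ into $n+1$ trains of length $N$, obtaining subgraphs $O_s$ and endomorphisms $\theta_s$ for $0\leq s\leq n$. The sets of cells outside the various $O_s$ are disjoint, and each $\theta_s$ preserves the number of particles in each of these sets. A monomial with $n$ particles misses one of them, so $(1-\theta_n)\cdots(1-\theta_0)=0$. Therefore, any cycle $x$ satisfies
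\[
x=\sum_{s=0}^n\theta_s(1-\theta_{s-1})\cdots(1-\theta_0)x,
\]
and each term is the image of a cycle under a minor map from a smaller graph.
\end{proof}

\section{Nests}\label{sec:nests}

The second mechanism cuts out the part of a cycle that lies in a given region and closes it up using nearby copies of that region.

\begin{definition}\label{def:nest}
Let $U\subseteq U^+$ be sets of vertices, and put $Z=\Nb(U)\cap U^+$ and $A=\Nb(U)\setminus U^+$. We say that $U^+$ \emph{caps} $U$ if the following exist.
\begin{enumerate}
\item Disjoint paths in $U^+\setminus U$, called \emph{legs}, one starting at each $z\in Z$ and passing in order through distinct vertices $z=z_0,z_1,\dots,z_n$.
\item Minor maps $\kappa_1,\dots,\kappa_n:\overline U\to G$ that fix $A$ pointwise and satisfy $\kappa_j(z)=z_j$. Their images, called \emph{caps}, have all their vertices in $A\cup(U^+\setminus U)$ and are disjoint outside $A$. The $j$th cap meets each leg only in the interval $(z_{j-1},z_j]$.
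\item A vertex of $U^+\setminus U$ lying in no leg or cap.
\end{enumerate}
A \emph{nest} is a sequence $\varnothing\neq U_0\subseteq\dots\subseteq U_n$ in which each term caps its predecessor.
\end{definition}

All of these data lie in $\overline U_n$. Hence the property of being the last term of a nest depends only on the isomorphism type of the pair $(\overline U_n,U_n)$.

\begin{proposition}\label{prop:nest}
A graph containing a nest is reducible.
\end{proposition}
\begin{proof}
Say that a cell is \emph{in} $U$ if it is a vertex of $U$ or an edge with an end in $U$. Suppose that $U^+$ caps $U$ and that $x\in D_n(G)$ is a cycle with at most $a$ particles in $U^+$, where $1\leq a\leq n$. We will find a cycle $x_0$, supported in a proper subgraph, such that $x-x_0$ has at most $a-1$ particles in $U$. Applying this statement to $U_{a-1}\subseteq U_a$ for $a=n,\dots,1$ leaves a cycle supported in $G-U_0$, which proves the proposition.

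Call a cell \emph{outer} if it is not in $U$. Let $y$ be the part of $x$ with exactly $a$ particles in $U$. Its outer particles lie in $G-U^+$. Since $x$ is a cycle, $\partial y$ has at least $n-a+1$ outer particles.

Let $O_j$ be the union of $G-U^+$, the parts of the legs from the vertices $z_j$ onward, and the caps with index greater than $j$. Form $G_j$ by attaching $\overline U$ to $O_j$ along $A$ and along the identifications $z\mapsto z_j$. Then $G_0$ is a proper subgraph of $G$, and we may regard $y$ as an element of each $D_n(G_j)$. Consider three maps $C(G_j)\to C(G_{j-1})$.
\begin{itemize}
\item The chain map $\sigma$ is the identity on $O_j$ and on the vertices of $U$. It prolongs the edges from $U$ to $z$ along the leg from $z_{j-1}$ to $z_j$.
\item The chain map $\kappa$ is the identity on $O_j$ and is $\kappa_j$ on $\overline U$. Its values are outer.
\item The linear map $\pi$ fixes the cells in $U$ and kills the outer cells.
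\end{itemize}
The maps $\sigma$ and $\kappa$ are separated, by the disjointness conditions in Definition \ref{def:nest}. So is $\pi+\kappa$. Indeed, the closure of a cell in $U$ meets $O_{j-1}$ only in $A$ and the vertices $z_{j-1}$, whereas $\kappa(c)$ avoids the latter and contains a vertex of $A$ only if the closure of $c$ does.

We construct $x_j\in D_n(G_j)$ for $j=n,\dots,0$, beginning with $x_n=y$, so that
\begin{enumerate}
\item[(i)] $x_j-y$ has more than $n-a$ outer particles, and
\item[(ii)] $\partial x_j$ has at least $\ell_j=2n-a+1-j$ outer particles.
\end{enumerate}
Given $x_j$, put $\ell=\ell_j$. Let $\Pi$ be $(\pi+\kappa)_*$ followed by the projection onto the monomials with exactly $\ell$ outer particles, and set
\[
x_{j-1}=\sigma_*x_j-\Pi x_j.
\]
Property (i) persists, because $\sigma(c)-c$ is outer for every cell $c$ and $\ell>n-a$.

For (ii), work modulo monomials with more than $\ell$ outer particles, and let $w$ be the part of $\partial x_j$ with exactly $\ell$. Then $\sigma_*\partial x_j\equiv w$. We also have $\Pi\partial x_j=w$, since $\kappa$ fixes outer cells and $\pi$ kills them. Finally, $\partial\Pi x_j\equiv\Pi\partial x_j$, since $\partial\pi-\pi\partial$ has outer values. Thus $\partial x_{j-1}\equiv0$, as required.

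Since $\ell_0>n$, the chain $x_0$ is a cycle. By (i), it has the desired property.
\end{proof}

\section{Clique minors}\label{sec:clique}

A graph with a large clique minor may look locally like a tree, in which case the closing up must take place far away. The difficulty is that the remaining particles may stand in the way. We therefore prove a stronger statement, which allows us to move them aside by induction.

A \emph{clique model} in $G$ is a family $\cX$ of disjoint connected sets of vertices, any two of which are joined by an edge. A \emph{coefficient complex based on} a set $A$ of vertices is a chain complex $V$ of free Abelian groups with a basis, together with a subset $o(v)\subseteq A$ for each basis element $v$, such that $\partial v$ involves only basis elements $v'$ with $o(v')\subseteq o(v)$. Let
\[
D_m(G;V)\subseteq V\otimes D_m(G)
\]
be the subcomplex spanned by the $v\otimes\beta$ for which the support of the monomial $\beta$ avoids $o(v)$. Supports of chains in $D_m(G;V)$ refer to the second factor only.

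\begin{theorem}\label{thm:avoid}
For all $m\leq n$ and $\alpha\geq0$, there is a number $f(m,\alpha)$ with the following property. If $\cX$ is a clique model in $G$ and $V$ is based on at most $\alpha$ vertices, then every cycle in $D_m(G;V)$ is a sum of cycles whose supports each meet at most $f(m,\alpha)$ members of $\cX$.
\end{theorem}

Taking $V=\Z$, we obtain the statement that we will use.

\begin{corollary}\label{cor:clique}
If $t>f(n,0)$, then every graph with a $K_t$ minor is reducible.
\end{corollary}

A set $P$ of cells is \emph{open} if it contains every edge at each of its vertices. Its \emph{boundary} $\bd P$ is the set of vertices outside $P$ that are ends of edges in $P$, and its \emph{order} is $|\bd P|$. Both $G-P$ and the closure $\overline P=P\cup\bd P$ are subgraphs. Given $\cX$, a \emph{piece} is an open set that contains no member of $\cX$. The closure of a piece meets at most $|\bd P|$ members, while the closure of any other open set meets them all.

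The combinatorial input to Theorem \ref{thm:avoid} is that the boundary of a suitable piece can be linked to the clique in a way that tolerates obstacles. The use of a largest minimizer in the proof follows the theory of important separators \cite{Marx}.

\begin{lemma}\label{lem:robust}
For every number $b$ and function $g:\mathbb N\to\mathbb N$, there is a number $h\geq b$ with the following property. Let $\cX$ be a clique model in $G$ with at least $h$ members, $A$ a set of at most $b$ vertices, and $P_0$ a piece of order at most $b$. Then there are pieces $P\subseteq W$ of order at most $h$ containing $P_0$, and a clique model $\cY$ in $G-W$ containing all but at most $h$ members of $\cX$, such that the following holds with $Z=\bd P$.

For every $\cY'\subseteq\cY$ with $|\cY'|\leq g(|Z|)$, there is a minor map $\psi$ from the complete graph on $Z\sqcup\{1,\dots,N\}$ to $G-P$ that fixes $Z$ pointwise. Apart from $Z$, the vertices of its image avoid $A$ and lie in the union of $W$ and at most $|Z|+N$ members of $\cY\setminus\cY'$.
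\end{lemma}
\begin{proof}
Suppose otherwise, choose a counterexample for each $h$, and form their ultraproduct. By \L o\'s's theorem, it suffices to verify the conclusion there for some finite $h$. For the rest of the proof, pieces are internal and of finite order. Since $\cX$ is now infinite, finite unions of pieces are pieces. Call a vertex \emph{dominant} if it lies in no piece.

\emph{Step 1: the piece $P$.} Among the pieces containing $P_0$ and the non-dominant vertices of $A$, choose $P$ with as few non-dominant boundary vertices as possible. Write $Z=Z_1\sqcup Z_2$, where $Z_2$ consists of the dominant vertices. Every piece containing $P$ then has at least $|Z_1|$ non-dominant boundary vertices. Put $M=2|Z|+|A|+g(|Z|)+1$.

\emph{Step 2: the piece $W$.} For pieces $W$ and $C\supseteq P$, let
\[
\bd_WC=(W\cap\bd C)\sqcup\{q\in Z_2\mid\text{some edge of $W$ at $q$ is not in $C$}\}.
\]
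We claim that $W$ can be chosen so that
\begin{equation}\label{eq:robust}
|\bd_WC|\geq|Z|\quad\text{for every piece $C\supseteq P$ of order less than $M$.}
\end{equation}
The cost $c_W(C)=M|\bd_WC|+|\bd C|$ is nondecreasing in $W$. It is submodular in $C$, as one checks a vertex at a time. Its minimum $c(W)$ over all $C\supseteq P$ is at most $c_W(P)\leq(M+1)|Z|$, so we may choose $W$ with $c(W)$ maximal.

By submodularity, the internal family of minimizers is closed under unions, so it has a largest member $C$. Enlarge $W$ to a piece $W'$ containing $C$, the non-dominant vertices of $\bd C$, and an edge outside $C$ at each $q\in Z_2$. Such an edge exists, for otherwise $C\cup\{q\}$ would be a piece. Since $c(W')=c(W)$, a minimizer $C'$ for $W'$ is also one for $W$, so $C'\subseteq C$. It follows that $\bd_{W'}C'$ contains $Z_2$ and every non-dominant vertex of $\bd C'$. Hence $c(W)\geq M|Z|$, which implies \eqref{eq:robust}.

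Property \eqref{eq:robust} survives enlargement of $W$. We may therefore assume that $W$ contains $P\cup Z_1$ and that no piece containing $W$ has smaller order.

\emph{Step 3: the model $\cY$.} Let $\cX_0$ consist of the members of $\cX$ that miss $\overline W$. Given a finite subfamily $I\subseteq\cX_0$, contract each member of $\cX_0\setminus I$ in $G-W$ to a vertex, called a \emph{terminal}. Let $r(I)$ be the largest number of disjoint paths from $\bd W$ to the terminals, each stopping at the first terminal it meets. Choose $I$ with $r=r(I)$ maximal, choose $r$ such paths, and let $J$ be the set of terminals that they reach.

Once the members of $J$ are uncontracted, the paths can be continued through them to any $r$ distinct terminals. Thus $r(I\cup J)=r$. By Menger's theorem, some set $\Sigma$ of $r$ vertices separates $\bd W$ from the terminals for $I\cup J$. Each vertex of $\Sigma$ lies on every maximum family of paths, so $\Sigma$ contains no terminal. Add to $W$ the vertices reachable from $\bd W$ in $G-W-\Sigma$, together with the edges at these vertices. The result is a piece with boundary contained in $\Sigma$, so $r=|\bd W|$.

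Let $\cY$ be the family $\cX_0\setminus I$, with each member of $J$ enlarged by its path. This is a clique model in $G-W$ containing all but finitely many members of $\cX$. The vertices of $\bd W$ lie in distinct members of $\cY$.

\emph{Step 4: the map $\psi$.} Given $\cY'$, call a member of $\cY$ \emph{blocked} if it belongs to $\cY'$ or meets $A\cup Z$. Let $F$ be the set of vertices of $\bd W$ lying in blocked members. Then $Z_2\subseteq F$ and $|F|+|Z|<M$. We claim that the graph $H=\overline W-P-(F\setminus Z)$ contains $|Z|$ disjoint paths from $Z$ to $\bd W\setminus F$.

If not, then some set $\Sigma$ of fewer than $|Z|$ vertices separates these two sets in $H$. Let $K$ be the set of vertices reachable from $Z\setminus\Sigma$ in $H-\Sigma$, and note that $K\setminus Z_2\subseteq W$. Let $C$ be the union of $P$, $K\setminus Z_2$, and the edges of $W$ with an end in $K$. Then $C\subseteq W$ is a piece with $\bd C\subseteq\Sigma\cup F$, so its order is less than $M$. Moreover, $\bd_WC\subseteq\Sigma$, since $F$ misses $W$ and since $C$ contains every edge of $W$ at a vertex of $Z_2\setminus\Sigma$. This contradicts \eqref{eq:robust}.

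Stop each of the $|Z|$ paths at its first vertex in $\bd W\setminus F$. Their interior vertices lie in $W\setminus P$, so they avoid $A$. Adjoin to each path the unblocked member of $\cY$ in which it ends, and choose $N$ further unblocked members. Spanning trees of these $|Z|+N$ pairwise adjacent sets define $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avoid}]
We use induction on $m$, the case $m=0$ being trivial. Let $V$ be based on $A$, with $|A|\leq\alpha$. Put $g(z)=\max_{m'<m}f(m',\alpha+z)$ and $b_0=\max(\alpha,2)$. Let $b_a$ be the number $h$ provided by Lemma \ref{lem:robust} for $b_{a-1}$ and $g$, and set
\[
f_0=3b_m+N+\max_{z\leq b_m}g(z).
\]
We first prove the following.

\smallskip
\noindent$(*)$ \emph{If $|\cX|\geq f_0$ and $e$ is an edge, then every cycle $x\in D_m(G;V)$ is the sum of a cycle supported in $G-e$ and cycles each meeting at most $f_0$ members of $\cX$.}
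\smallskip

Put $W_0=\{e\}$. For $a=1,\dots,m$, apply Lemma \ref{lem:robust} with $P_0=W_{a-1}$, and call the resulting larger piece $W_a$. Fix $a$, let $P$, $Z$, $W=W_a$, and $\cY$ be as in the lemma, and suppose that $x$ has at most $a$ particles in $W$. We will subtract cycles, each meeting at most $f_0$ members of $\cX$, so as to leave at most $a-1$ particles in $P\supseteq W_{a-1}$. Doing so for $a=m,\dots,1$ proves $(*)$.

Let $V'$ be the quotient of $D_a(G;V)$, taken with integer coefficients, by the span of the terms with fewer than $a$ particles in $P$. It has a basis of elements $v\otimes\beta$ with all particles of $\beta$ in $P$. Let $o(v\otimes\beta)$ be the set of vertices of $G-W$ that lie in $o(v)$ or in the support of $\beta$. Then $V'$ is a coefficient complex for $G-W$, based on at most $\alpha+|Z|$ vertices.

The part $y$ of $x$ with exactly $a$ particles in $P$ has its other particles in $G-W$, and it is a cycle in $D_{m-a}(G-W;V')$. By induction, $y=\sum_sy_s$, where $y_s$ is a cycle whose support in $G-W$ meets only a subfamily $\cY_s\subseteq\cY$ of size at most $g(|Z|)$. Fix $s$, and let $\psi$ be the minor map provided by the lemma for $\cY'=\cY_s$.

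We close up $y_s$ by subtracting a mirror image of $P$. Let $\mu$ be a $d$-design of maps $\tau$ from the vertices of $P$ to $\{1,\dots,N\}$. Extended by the identity on $Z$, each $\tau$ is a simplicial map from $\overline P$ to the complete graph on $Z\sqcup\{1,\dots,N\}$. The chain map $1-\psi\tau:C(\overline P)\to C(G)$ vanishes on $Z$, so it descends to $C(\overline P)/C(Z)$. Consequently, the assignment
\[
v\otimes\beta\gamma\longmapsto\sum_\tau\mu(\tau)\;v\otimes\big((1-\psi\tau)_*\beta\big)\gamma,
\]
where $\gamma$ is the product of the particles in $G-W$, carries $y_s$ to a cycle $\hat y_s$ in $V\otimes\Sym(G)\otimes\Lambda$.

To see that $\hat y_s\in D_m(G;V)$, expand the displayed expression as a signed sum, over factorizations $\beta=\pm\beta'\beta''$, of terms
\[
v\otimes\beta'\cdot\psi_*\Big(\sum_\tau\mu(\tau)\,\tau_*\beta''\Big)\cdot\gamma.
\]
The inner sum depends only on a marginal of $\mu$ on at most $2n$ vertices, so it is a combination of admissible monomials. Its image under $\psi_*$ avoids $P$. This image can meet $Z$, $A$, or the support of $\gamma$ only at vertices of $Z$ in the support of $\beta''$, and such vertices are avoided by $o(v)$, $\beta'$, and $\gamma$. Thus $\hat y_s\in D_m(G;V)$.

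The chain $\hat y_s-y_s$ has fewer than $a$ particles in $P$, so the same is true of $x-\sum_s\hat y_s$. The support of $\hat y_s$ meets at most $g(|Z|)+2|Z|+N$ members of $\cY$, hence at most $f_0$ members of $\cX$. This proves $(*)$.

Now write $\cX=\{X_1,\dots,X_r\}$, where we may assume $r>f_0$. For $j=1,\dots,r-f_0$ in turn, delete the edges with an end in $X_j$ one at a time. Before each deletion, apply $(*)$ to the current graph and the model $\{X_{j+1},\dots,X_r\}$. Each cycle split off in this process, as well as the final remainder, lies in a subgraph in which the vertices of some initial list of members are isolated, and it meets at most $f_0+1$ of the other members. The differential does not affect particles at isolated vertices. Each such cycle therefore splits further into cycles in which these particles, at most $m$ in number, are the same in every monomial. We may take $f(m,\alpha)=f_0+m+1$.
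\end{proof}

\section{Excluded minors}\label{sec:excluded}

It remains to find a train or a nest in a large graph with no $K_t$ minor. We use two standard facts about such graphs. First, there is an integer $c=c(t)$ such that a graph with $v$ vertices and no $K_t$ minor has at most $cv$ edges \cite{Mader}. Second, for each $\epsilon>0$, one can delete at most $\epsilon v$ of its vertices so as to leave components of size bounded in terms of $\epsilon$ and $t$. This follows from the separator theorem of \cite{AST} by the recursion of \cite{LT}. The next observation is also well known; compare \cite{Gaj}.

\begin{lemma}\label{lem:neighborhoods}
Suppose that $G$ has no $K_t$ minor, and let $X$ be a set of vertices. As $U$ runs over a family of disjoint connected sets in $G-X$, the set $\Nb(U)\cap X$ takes at most $(c+4^c)|X|+1$ values.
\end{lemma}
\begin{proof}
Go through the family in order. Whenever a set has two neighbors in $X$ that are not yet joined, use it to join them. We obtain a minor $H$ of $G$ with vertex set $X$, so at most $c|X|$ sets are used. For any other set $U$, the set $\Nb(U)\cap X$ is a clique of $H$. Every nonempty subgraph of $H$ has a vertex of degree at most $2c$, so $H$ has at most $4^c|X|+1$ cliques.
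\end{proof}

Fix a sequence $G_s$ of graphs with no $K_t$ minor whose numbers of vertices tend to infinity. Let $\mathbf G$ be their ultraproduct, and let $\nu$ be the Loeb probability measure on its vertices obtained from normalized counting measure. Almost every vertex has finite degree, and the degree is integrable.

A \emph{cluster} is a component $\Gamma$ of the subgraph induced on the vertices of finite degree. An \emph{apex} of $\Gamma$ is a vertex of infinite degree adjacent to $\Gamma$. The relation of lying in a common cluster is a countable union of graphs of internal partial bijections, each of which preserves $\nu$. Thus, the clusters meeting a null set form a null set. Moreover, the \emph{mass transport principle} holds: for a measurable function $m\geq0$ on this relation,
\[
\int\sum_vm(u,v)\,d\nu(u)=\int\sum_um(u,v)\,d\nu(v).
\]

Let $U$ be a finite connected subset of a cluster $\Gamma$, so that $\overline U$ is a finite subgraph of $\mathbf G$. We say that $U$ is \emph{linked} if the vertices of $\Nb(U)\cap\Gamma$ are the initial vertices of disjoint rays in $\Gamma-U$. A finite subset of $\Gamma$ \emph{separates} if its removal leaves at least two infinite components. A \emph{copy} of $U$ is a set $U'\subseteq\Gamma$ with an isomorphism $(\overline U,U)\cong(\overline{U'},U')$ that respects three properties: that a given vertex is an apex, that a given subset separates, and that $U$ is linked. We call $\Gamma$ \emph{recurrent} if infinitely many sets occur as copies of each such $U$.

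\begin{lemma}\label{lem:cluster}
Either some $G_s$ contains a train of length $(n+1)N$, or there is a recurrent cluster with finitely many apices and with one or two ends.
\end{lemma}
\begin{proof}
Call a connected set \emph{$r$-small} if it has at most $r$ vertices, each of degree at most $r$. Such a set meets a number of others that is bounded in terms of $r$.

Suppose that the finite clusters have positive measure. Then there are $r$ and $\delta>0$ such that, for every $D$, almost all $G_s$ contain $\delta|V(G_s)|$ disjoint $r$-small sets whose outside neighbors all have degree greater than $D$. There are at most $2c|V(G_s)|/D$ vertices of degree greater than $D$. For large $D$, Lemma \ref{lem:neighborhoods} therefore yields as many of these sets as we like with the same set $A$ of neighbors. Among them are $(n+1)N$ whose closures are isomorphic over $A$, and these closures form a train with $k=0$. We may thus assume that almost every cluster is infinite.

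If the clusters with at least $t$ apices had positive measure, the same argument would give $t$ disjoint connected sets with $t$ common neighbors, and hence a $K_t$ minor. So almost every cluster has finitely many apices.

The relation of being a copy sorts finite connected sets into countably many types, and the union $Y$ of the sets of a given type is measurable. In each cluster whose intersection with $Y$ is finite and nonempty, let every vertex distribute unit mass evenly over this intersection. The recipients obtain infinite mass, so such clusters form a null set. Hence almost every cluster is recurrent.

Finally, we apply the Burton--Keane argument. Call an $r$-small set a \emph{fork} if its removal leaves at least three infinite components of its cluster, and let $Y$ be the union of the forks. It suffices to show that $\nu(Y)=0$ for each $r$. Choose an internal set $X$ with $\nu(X)\leq\epsilon$ such that the components of $\mathbf G-X$ are finite. The union $Y'$ of the forks that avoid $X$ satisfies $\nu(Y\setminus Y')=O_r(\epsilon)$.

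If a component $U$ of $\Gamma-X$ contains $j\geq1$ disjoint forks, then at least $j+2$ edges of $\Gamma$ leave $U$. To see this, contract the forks, attach a leaf for each departing edge, and take a minimal tree containing these leaves; each fork is a vertex of degree at least three in this tree. Thus $|Y'\cap U|$ is at most a constant, depending on $r$, times the number of edges from $U$ to $X\cap\Gamma$. By mass transport, $\nu(Y')=O_r\big(\int_X\deg\,d\nu\big)$. This integral tends to zero with $\epsilon$, so $\nu(Y)=0$.
\end{proof}

The two cases are treated by similar inductions. The first uses a variant of the weak linking lemma of Bowler et al.\ \cite[Lem. 4.3]{Bow}.

\begin{lemma}\label{lem:one end}
If a recurrent cluster $\Gamma$ has one end and finitely many apices, then $\mathbf G$ contains a nest of finite subsets of $\Gamma$.
\end{lemma}
\begin{proof}
Every finite subset of $\Gamma$ lies in a linked set. Indeed, a finite connected superset with as few neighbors in $\Gamma$ as possible is linked, by Menger's theorem. It therefore suffices to show that any linked set $U$ has a copy that is capped by a linked set. Since a copy of the last term of a partial nest is again the last term of such a nest, the lemma then follows by induction.

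Let $k=|\Nb(U)\cap\Gamma|$, and fix disjoint rays $\rho_1,\dots,\rho_k$ in $\Gamma$. We claim that, given a finite set $X\subseteq\Gamma$, all but finitely many copies $U'$ have the following property. The graph $\overline{U'}$ avoids $X$, and there are $k$ disjoint paths in $\Gamma-X-U'$ from $Z'=\Nb(U')\cap\Gamma$ to vertices $r_i\in\rho_i$, where the part of $\rho_i$ after $r_i$ avoids $X$, $\overline{U'}$, and these paths.

For the claim, replace the $\rho_i$ by tails avoiding $X$. Since $\Gamma$ is locally finite with one end, each finite set $Y$ lies in a finite set $Y'$ containing a connected set $Q\subseteq Y'\setminus Y$ that meets every path from $Y$ to $\Gamma\setminus Y'$. Apply this observation $k$ times in succession, beginning with the union of $X$ and the initial vertices of the $\rho_i$. We obtain disjoint sets $Q_1,\dots,Q_k$ inside a finite set $Y$. For all but finitely many copies, $\overline{U'}$ avoids $Y$. Apply the observation $k$ more times, beginning with $Y\cup U'\cup Z'$, to obtain $Q_{k+1},\dots,Q_{2k}$ inside a finite set $Y^+$. Choose $r_i$ after the last visit of $\rho_i$ to $Y^+$, and delete from $\Gamma$ the set $X$ and the part of each $\rho_i$ after $r_i$.

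A set of fewer than $k$ vertices misses one of the $k$ disjoint rays starting at $Z'$. It also misses some $\rho_i$, some $Q_p$ with $p\leq k$, and some $Q_q$ with $q>k$. That ray from $Z'$ meets $Q_p\cup Q_q$ before it can reach $X$ or leave $Y^+$, and $\rho_i$ meets both $Q_p$ and $Q_q$ before $r_i$. So the set does not separate $Z'$ from $\{r_1,\dots,r_k\}$ in the remaining graph, and Menger's theorem supplies the $k$ paths. They avoid $U'$, since a path could leave $U'$ only through a second vertex of $Z'$. This proves the claim.

Apply the claim repeatedly, each time taking $X$ to contain the earlier copies, their paths, and the initial segments of the $\rho_i$ up to the earlier vertices $r_i$. Each copy determines a bijection from $\Nb(U)\cap\Gamma$ to the set of rays and an injection from the apices in $\overline U$ to the apices of $\Gamma$. Choose $n+1$ copies for which these data agree, and let $U'$ be the first. Its paths, continued along the rays, are legs for $U'$. The other $n$ copies, with their paths, are caps, the vertices $z_j$ being the corresponding $r_i$. Any linked set containing $U'$, the legs, the parts of the caps in $\Gamma$, and one further vertex caps $U'$.
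\end{proof}

\begin{lemma}\label{lem:two ends}
If a recurrent cluster $\Gamma$ has two ends and finitely many apices, then $\mathbf G$ contains trains of every length with finite blocks.
\end{lemma}
\begin{proof}
Let $A$ be the set of apices. Call a separating set of minimum size $k$ a \emph{cut}. By Menger's theorem, there are $k$ disjoint double rays joining the ends, each of which meets every cut exactly once. A \emph{segment} is a finite connected separating set $U$ such that $\Nb(U)\cap\Gamma$ is the disjoint union of two cuts. The double rays all enter a segment through one of its cuts and leave through the other. Note also that disjoint finite connected separating sets are linearly ordered by their position between the two ends.

By recurrence, there are three disjoint finite connected sets that each contain a cut. Remove a cut from each of the outer two. The component containing the middle set is a segment. We show by induction on $L$ that some segment $U$ carries a train of length $L$ with vertex set $A$ as in Definition \ref{def:train}, whose blocks together contain exactly the edges of $\overline U$, and whose tuples $S_0$ and $S_L$ are the two cuts of $U$. For $L=1$, the double rays provide the required paths.

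Given such a segment, each of its copies is a segment carrying a train. Choose $k!+1$ copies whose closures are disjoint in $\Gamma$, which agree on apices, and which all point in the same direction along the double rays. Inside each copy, replace the double rays by the paths of its train. We obtain $k$ disjoint paths that traverse all of the copies in turn, from $S_0$ to $S_L$ in each. Each copy numbers these paths through the ordering of its tuples, and two of the copies give the same numbering. Call the earlier $U'$ and the later $U''$, and mark their tuples accordingly.

The component $U^+$ of $\Gamma-(S_0'\cup S_L'')$ containing $U'$ is a segment, and it contains $U''$. Let $R_{L+1}$ consist of $A$ and the edges of $\overline{U^+}$ not in $\overline{U'}$, with their ends. Since $U'$ separates, $R_{L+1}$ meets $\overline{U'}$ only in $A\cup S_L'$. The $k$ paths join $S_L'$ to $S_L''$ in order within $R_{L+1}$. The last block of $U'$ is isomorphic over $A$ to the last block of $U''$, and prolonging this isomorphism backward along the $k$ paths gives the minor map $\varphi_L$. Thus $U^+$ carries a train of length $L+1$.
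\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irreducible}]
Suppose that there are irreducible graphs $G_s$ whose numbers of vertices tend to infinity. By Corollary \ref{cor:clique}, they all exclude some fixed $K_t$ as a minor. By Propositions \ref{prop:train} and \ref{prop:nest}, none contains a train of length $(n+1)N$ or a nest. Lemmas \ref{lem:cluster}, \ref{lem:one end}, and \ref{lem:two ends} then produce one of these two structures in $\mathbf G$. It is determined by finitely many vertices of finite degree, together with their neighbors and apices. By \L o\'s's theorem, it occurs in almost all $G_s$, a contradiction.
\end{proof}

\section{Edge stabilization}\label{sec:stabilization}

We turn to uniformity in the number of particles. The argument uses very little about graphs, so we state it in algebraic terms.

Let $\cO$ be a Noetherian local ring with infinite residue field, $L$ a finite free $\cO$-module, and $R=\Sym_\cO(L)$, graded by weight. A \emph{system} is a finite family of linear maps $\delta_v:V_v\to L$, with each $V_v$ finite free, such that the images of every subfamily span a direct summand of $L$. Its \emph{complex} is the tensor product over $R$
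\[
K=\bigotimes_v\big(R\otimes V_v\xrightarrow{\ \delta_v\ }R\big),
\]
where $V_v$ lies in degree $1$ and weight $1$. For a graded $R$-module $M$, write $T(M)$ for the submodule of elements killed by a power of the ideal $LR$.

\begin{lemma}\label{lem:weights}
If $K$ is the complex of a system, then $T(H_i(K))$ vanishes in weights greater than $2i$, and $H_i(K)$ is generated in weights at most $2i$.
\end{lemma}
\begin{proof}
We use induction on $i$ and, for fixed $i$, on the rank of $L$. Write $M=H_i(K)$. If $L=0$, then $M$ is concentrated in weight $i$.

Otherwise, choose $x\in L$ that is a nonzerodivisor on $H_j(K)/T(H_j(K))$ for all $j$ and that lies, modulo the maximal ideal of $\cO$, in none of the proper summands spanned by subfamilies. Such an $x$ exists. Indeed, no associated prime of these modules contains $L$, so by Nakayama's lemma we need only avoid finitely many proper subspaces of a vector space over an infinite field. The empty subfamily ensures that $x$ is part of a basis of $L$. The quotient $K/xK$ is then the complex of a system over $L/\cO x$.

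The kernel of $x$ on $H_{i-1}(K)$ lies in $T(H_{i-1}(K))$, which vanishes in weights greater than $2i-2$. The long exact sequence for multiplication by $x$ therefore shows that
\begin{equation}\label{eq:section}
M/xM\longrightarrow H_i(K/xK)
\end{equation}
is injective, and bijective in weights at least $2i$. The target is generated in weights at most $2i$ by induction. Hence $M_{w+1}=LM_w+xM_w=LM_w$ for $w\geq2i$, which is the second assertion.

For the first, we may assume that the images of the $\delta_v$ span $L$. Otherwise, $K$ is extended from a polynomial ring on fewer variables, and $T(M)=0$. Fix $v$ and a basis element $\xi\in V_v$, and let $K^v$ be the complex of the system with $v$ omitted. There is an exact sequence
\[
0\to(R\xi\to R)\otimes_RK^v\to K\to(V_v/\cO\xi)\otimes_\cO K^v\to0,
\]
in which the last term is shifted by one in degree and in weight. By induction on $i$, an element of $T(M)$ of weight at least $2i$ vanishes in the homology of the last term. It therefore comes from the homology of the first, which is killed by $\delta_v(\xi)$. As $v$ and $\xi$ are arbitrary, $L$ kills $T(M)$ in weights at least $2i$.

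By the choice of $x$, we have $T(M)\cap xM=xT(M)$, and we have just seen that this module vanishes in weights greater than $2i$. In these weights, \eqref{eq:section} thus embeds $T(M)$ in $T(H_i(K/xK))$, which vanishes there by induction.
\end{proof}

The connection to configuration spaces is through the reduced \'Swi\k{a}tkowski complex \cite{Sw,ADK1}. Let $V_v$ be the group spanned by the differences of half-edges at the vertex $v$, and let $\delta_v:V_v\to\Z^E$ send each half-edge to its edge.

\begin{theorem}[{\cite[Thm. 2.10 and Def. 2.11]{ADK2}}]\label{thm:swiatkowski}
If $G$ has no isolated vertices and $\Lambda$ is a commutative ring, then $H_*(B(G);\Lambda)$ is isomorphic, as a bigraded $\Lambda[E]$-module, to the homology of $\bigotimes_v\big(\Lambda[E]\otimes V_v\to\Lambda[E]\big)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
We prove the weight bound with coefficients in any Noetherian commutative ring $\Lambda$. For a maximal ideal $\mathfrak p$, the localization $\cO=\Lambda[s]_{\mathfrak p\Lambda[s]}$ is a Noetherian local ring with infinite residue field, and it is faithfully flat over $\Lambda_{\mathfrak p}$. It therefore suffices to treat coefficients in $\cO$. The images of any set of the maps $\delta_v$ are spanned by differences of basis elements of $\cO^E$, so the quotient by their span is free. Thus, these maps form a system, and the bound follows from Lemma \ref{lem:weights} and Theorem \ref{thm:swiatkowski}. The second assertion follows from the first and Theorem \ref{thm:main}.
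\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
The $q$-torsion in $H_i$ is the image of the Bockstein homomorphism from $H_{i+1}(-;\Z/q)$, which commutes with embeddings and with edge stabilization. By Theorem \ref{thm:main} with $\Lambda=\Z/q$, the torsion in $H_*(F_n(G))$ is therefore generated by images of torsion classes in the groups $H_*(F_n(H))$ with $H\in\cG_n$. These are finitely many finitely generated Abelian groups, which proves the second claim.

For the first claim, we may discard the isolated vertices of $G$, since $B_n(G)$ is a disjoint union of configuration spaces of the remaining graph. By the weight bound with $\Lambda=\Z/q$ and Theorem \ref{thm:main}, the torsion in $H_i(B(G))$ is generated over $\Z[E]$ by images of torsion classes in the finitely many groups $H_i(B_m(H))$ with $m\leq2i+2$ and $H\in\cG_m$.
\end{proof}

\end{document}
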